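\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\ns}{\nabla^{\mathrm s}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[H\"older exponents in the Nash--Kuiper theorem]{H\"older exponents in the
Nash--Kuiper theorem: $1/4$ in every dimension and $1/3$ in dimension three}
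\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Nash--Kuiper theorem on isometric immersions and embeddings of compact
$n$-dimensional manifolds into $\R^{n+1}$ holds in the class $C^{1,\alpha}$ for every
$\alpha<1/4$, whatever the dimension, and for every $\alpha<1/3$ when $n=3$. The best
exponent known before was $1/(2n-1)$. The metric is only assumed to be of class
$C^{0,2\alpha}$. Under this assumption the regularity that we obtain is optimal, even
among maps of arbitrarily large codimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{S1}

This paper constructs isometric hypersurfaces whose tangent planes are H\"older
continuous with an exponent that does not deteriorate as the dimension grows. We first
recall the problem and state the result. Then we explain the arguments informally, one
section at a time.

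If a H\"older continuous map satisfies a quadratic differential constraint, then its
mollification violates the constraint by an amount that is quadratic in the oscillation
of the map. Haj\l{}asz, Mirra and Schikorra \cite[Theorem~7.2]{HMS} use this estimate for
the contact equation, and they derive from it rigidity of H\"older mappings into the
Heisenberg groups. For smaller exponents the contact equation is flexible, as Schikorra
\cite{Sch} has shown by adapting the corrugations of Nash. The prototype for both sides of
this picture is the equation of isometric immersions,
\[
u^*e=g,\qquad u:\cM\to\R^{n+1},
\]
where $(\cM,g)$ is an $n$-dimensional Riemannian manifold and $e$ is the Euclidean metric.

An immersion is \emph{short} if $u^*e\le g$. Nash \cite{Nash} and Kuiper \cite{Kuiper}
proved that every short immersion is a uniform limit of isometric immersions of class
$C^1$. Borisov \cite{Bor1} proved that this fails for convex surfaces in the class
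$C^{1,\alpha}$, $\alpha>2/3$. Conti, De Lellis and Sz\'ekelyhidi \cite{CDS} gave a short
proof based on the mollification estimate. The problem is to find the exponents $\alpha$
for which the Nash--Kuiper theorem survives. Gromov \cite[Question~36]{Gromov} suggested
the threshold $1/2$, while the analogy with Onsager's conjecture points to $1/3$.

The range $\alpha<1/(1+n+n^2)$ was announced by Borisov \cite{Bor2} and established in
\cite{CDS}. For $n=2$, De Lellis, Inauen and Sz\'ekelyhidi \cite{DIS} reached $1/5$. Cao
and Sz\'ekelyhidi \cite{CS} extended these local results to compact manifolds. Cao, Hirsch
and Inauen \cite{CHI} obtained $\alpha<1/(1+n^2-n)$, which is the Onsager exponent when
$n=2$. Finally, Inauen \cite{Inauen} obtained
\[
\alpha<\frac{1}{2n-1}.
\]
All these bounds tend to zero as $n\to\infty$. As far as we know, exponents independent of
$n$ are available in the literature only when the codimension grows with $n$, as in the
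work of K\"all\'en \cite{Kallen}; see also \cite{LL}. Our result is the following.

\begin{theorem}
\label{T:main}
Let $\cM$ be a smooth compact manifold of dimension $n\ge2$, with or without boundary.
Assume that
\[
0<\alpha<\tfrac14,
\qquad\text{or that}\qquad
n\le3\ \text{ and }\ 0<\alpha<\tfrac13 .
\]
Let $g$ be a Riemannian metric on $\cM$ of class $C^{0,2\alpha}$. Then every short
immersion $\underline u\in C^1(\cM;\R^{n+1})$ is a uniform limit of isometric immersions of
class $C^{1,\alpha}$. If $\underline u$ is an embedding, they can be chosen to be
embeddings.
\end{theorem}

For example, round spheres and flat tori of every dimension embed isometrically, in
codimension one and in the class $C^{1,\alpha}$, $\alpha<1/4$, into arbitrarily small
balls. Every closed orientable $3$-manifold immerses into $\R^4$ \cite{Hirsch}, so with any
smooth metric it immerses isometrically in the class $C^{1,\alpha}$ for all $\alpha<1/3$.

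The conclusion cannot be improved for metrics of class $C^{0,2\alpha}$, and additional
codimension does not help (Proposition~\ref{P:sharp}). Thus, for metrics of class
$C^{0,\beta}$ with $\beta<1/2$, one normal direction already gives the best possible
regularity. On the other hand, we do not find the threshold for smooth metrics, and
Gromov's question remains open.

The proof rests on a model problem. At a small scale, consider a hypersurface with second
fundamental form $H$ whose metric falls short of $g$ by $R$. After a normal displacement
$v$ and a tangential displacement $w$, it falls short, to leading order, by
\[
\cD=R+2vH-(dv)^2-2\ns w,
\]
where $\ns w$ is the symmetric gradient. This is the Monge--Amp\`ere system studied in
\cite{LP,Lew}. We call an exponent $\kappa$ \emph{attainable} if, for large $\Lambda$, one
can achieve $|\cD|\le\Lambda^{-1}$ with $|\nabla^2v|\le\Lambda^\kappa$. An attainable
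$\kappa$ yields all $\alpha<1/(1+2\kappa)$. In the earlier constructions $v$ is a sum of
plane waves. Each wave interacts with the Hessians of the preceding ones, and this forces
gaps between the frequencies. The number of gaps grows with $n$, and so does $\kappa$.

In Section~\ref{S3} we use an entire approximate solution as the \emph{phase} of a single
wave. Suppose that $A$ removes the larger part of $R$. Let $B$ remove most of what is left,
but construct $B$ on a flat background, as if a second normal direction were available.
Then, for a small constant $b$, the function
\[
A+\sqrt2\,b\sin(B/b)
\]
does the work of both $A$ and $B$. It costs one gap, no matter how many waves $B$ contains.
The resulting error oscillates too fast to be corrected at once. However, for the right
choice of $b$ it is bounded in $C^{0,\beta}$, and so it is acceptable as an input of the
next step. If $\beta<1/2$, this turns any exponent $\kappa>1/\beta-1/2$ into a smaller one.
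By iteration, every $\kappa>3/2$ is attainable in every dimension.

Section~\ref{S4} deals with $n=3$. Two directions are treated alternately, as one does for
surfaces. The deficit in the third direction is transferred to one of the other two by
bending the coordinate surfaces, with no normal displacement. The bending fits into a gap
that the two-dimensional scheme needs anyway, and every $\kappa>1$ turns out to be
attainable. The key steps of the paper are Lemmata~\ref{L:improve} and~\ref{L:bend}.
Lemma~\ref{L:remove} is a version, in curvilinear coordinates, of the iterated integration
by parts from \cite{CHI}, combined as there with K\"all\'en's iteration \cite{Kallen}.

In Section~\ref{S5} we pass from the model problem to immersions. A general principle of
this kind is due to Inauen and Lewicka \cite{IL}. We give a self-contained argument,
because we need compact manifolds and the endpoint relation between the regularity of $g$
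and that of $u$. It uses mollification as in \cite{CDS} and cut-offs in the spirit of
\cite{CS}.

It remains to describe Section~\ref{S2}. There we fix notation, recall the mollification
estimate, and record the algebraic properties of the model problem.

\section{Preliminaries}
\label{S2}

\subsection{Notation}
The letter $C$ stands for a constant that may change from line to line, and $X\lesssim Y$
means $X\le CY$. Norms on finite dimensional spaces are Euclidean, and
$\|f\|_{C^k}=\max_{0\le j\le k}\|D^jf\|_\infty$.

By a \emph{tensor} we mean a symmetric covariant $2$-tensor field, and $I$ is the Euclidean
metric of $\R^n$. The symmetric product of $1$-forms is
$\sigma\tau=\frac12(\sigma\otimes\tau+\tau\otimes\sigma)$. The symbol $\nabla$ always refers
to the Euclidean connection, also when we use curvilinear coordinates. We write $\ns w$ for
the symmetric part of $\nabla w$, so that $\nabla^2f=\ns df$ and
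\begin{equation}
\label{E:prod}
\ns(f\sigma)=df\,\sigma+f\,\ns\sigma .
\end{equation}
We write $S\equiv T$ if $S-T=\ns w$ for some $1$-form $w$. In each such statement $w$ is
explicit: it comes from \eqref{E:prod} or from Lemma~\ref{L:wave}.

\subsection{H\"older continuous functions and mollification}
For $0<\beta<1$ let $[f]_\beta$ be the H\"older seminorm on $\R^n$. For $\lambda>0$ put
\[
\|f\|_{(\lambda)}=\|f\|_\infty+\lambda^{-\beta}[f]_\beta .
\]
This norm decreases as $\lambda$ increases, and
\begin{equation}
\label{E:norm}
\|f_1f_2\|_{(\lambda)}\le\|f_1\|_{(\lambda)}\|f_2\|_{(\lambda)},
\qquad
\|f\|_{(\lambda)}\le3\|f\|_\infty+\lambda^{-1}\|Df\|_\infty .
\end{equation}
Fix a radial function $\eta\ge0$ with $\int\eta=1$, smooth and compactly supported in the
open unit ball. The next lemma is the commutator estimate of \cite{CDS} at unit scale.

\begin{lemma}
\label{L:moll}
Let $u$ be a $C^1$ map such that $|Du(y)-Du(x)|\le s$ for $y\in B(x,1)$, and let
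$\tilde u=u*\eta$. Then, at the point $x$,
\[
|\tilde u-u|+|D\tilde u-Du|\le2s,\qquad
|D^{j+2}\tilde u|\le C_js,\qquad
\big|D^j\big((u^*e)*\eta-\tilde u^*e\big)\big|\le C_js^2
\]
for all $j\ge0$.
\end{lemma}

\begin{proof}
None of these expressions changes if we subtract an affine map from $u$. We may therefore
assume that $u(x)=0$ and $Du(x)=0$. Then $|u|,|Du|\le s$ on $B(x,1)$, and it suffices to
put the derivatives on $\eta$.
\end{proof}

\subsection{The model problem}
\begin{definition}
Let $H$ and $R$ be tensors on $\R^n$. The \emph{defect} of a function $v$ and a $1$-form $w$
is
\[
\cD(H,R;v,w)=R+2vH-(dv)^2-2\ns w .
\]
\end{definition}

Note that $\cD(tH,t^2R;tv,t^2w)=t^2\cD(H,R;v,w)$ for every constant $t$. Perturbations can
be applied one after another, provided that $H$ is updated.

\begin{lemma}
\label{L:comp}
If $H_1=H+\nabla^2v_1$ and $R_1=\cD(H,R;v_1,w_1)$, then
\[
\cD(H_1,R_1;v_2,w_2)=\cD(H,R;\,v_1+v_2,\,w_1+w_2-v_2\,dv_1).
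\]
\end{lemma}

\begin{proof}
By \eqref{E:prod}, $\ns(v_2\,dv_1)=dv_1\,dv_2+v_2\nabla^2v_1$. Now expand both sides.
\end{proof}

\begin{definition}
\label{D:att}
A number $\kappa>0$ is \emph{attainable in dimension $n$} if there is an integer $N\ge1$
with the following property. For every sufficiently large $\Lambda$ there is a constant
$C_\Lambda$ such that, for all smooth tensors $H,R$ on $\R^n$ with
\begin{equation}
\label{E:data}
\|H\|_{C^N}+\|R-I\|_{C^N}\le\tfrac14,
\end{equation}
there are $v\in C^2$ and $w\in C^1$ satisfying
\[
\|\cD(H,R;v,w)\|_\infty\le\Lambda^{-1},\qquad
\|\nabla^2v\|_\infty\le\Lambda^\kappa,\qquad
\|v\|_{C^2}+\|w\|_{C^1}\le C_\Lambda .
\]
\end{definition}

\subsection{Corrugations}
We will need the following identity with nonlinear phases $\theta$.

\begin{lemma}
\label{L:wave}
Given $b,\theta\in C^2$, let $v=\sqrt2\,b\sin\theta$ and
$w=\frac14b\cos2\theta\,db-\frac14b^2\sin2\theta\,d\theta$. Then
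\[
(dv)^2+2\ns w=b^2(d\theta)^2+(db)^2
+\tfrac12\cos2\theta\,\big(b\nabla^2b-(db)^2\big)-\tfrac12b^2\sin2\theta\,\nabla^2\theta .
\]
\end{lemma}

\begin{proof}
Add the identities
\begin{align*}
(dv)^2&=b^2(1+\cos2\theta)(d\theta)^2+2b\sin2\theta\,db\,d\theta+(1-\cos2\theta)(db)^2,\\
2\ns w&=-b^2\cos2\theta\,(d\theta)^2-2b\sin2\theta\,db\,d\theta\\
&\qquad+\tfrac12\cos2\theta\,\big((db)^2+b\nabla^2b\big)
-\tfrac12b^2\sin2\theta\,\nabla^2\theta .\qedhere
\end{align*}
\end{proof}

Recall the decomposition of Nash \cite{Nash}. There are linear functions
$\xi_1,\dots,\xi_m$ on $\R^n$, and smooth functions $a_1,\dots,a_m$ on the space of
symmetric matrices, such that
\[
R=\sum_{j=1}^ma_j(R)^2(d\xi_j)^2\qquad\text{whenever }|R-I|\le\tfrac12 .
\]
Indeed, every positive definite matrix is the sum of a basis of rank one matrices, so
nearby matrices have positive coordinates in this basis. These local decompositions are
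glued with a partition of unity consisting of squares.

Let $R$ be a smooth tensor with $|R-I|\le\frac12$, and write $a_j=a_j(R)$. Given frequencies
$\lambda_j$, put
\begin{equation}
\label{E:plane}
v=\sum_{j=1}^mv_j,\qquad v_j=\sqrt2\,\lambda_j^{-1}a_j\sin(\lambda_j\xi_j).
\end{equation}
Lemmata~\ref{L:comp} and~\ref{L:wave} provide $w$ such that $\cD(H,R;v,w)=\sum_jE_j$, where
\begin{equation}
\label{E:Ej}
E_j=2v_j\Big(H+\sum_{i<j}\nabla^2v_i\Big)
-\frac{(da_j)^2}{\lambda_j^2}
-\frac{\cos(2\lambda_j\xi_j)}{2\lambda_j^2}\big(a_j\nabla^2a_j-(da_j)^2\big).
\end{equation}

\section{Approximate solutions as phases}
\label{S3}

The aim of this section is the following result.

\begin{theorem}
\label{T:all}
Every $\kappa>3/2$ is attainable in every dimension.
\end{theorem}

We will prove a stronger statement, which also controls a H\"older seminorm of the defect.
Fix
\[
0<\beta<\tfrac12,\qquad\kappa_*=\frac1\beta-\frac12 .
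\]
For $L\ge4$ let $\cP_L$ be the set of pairs of tensors $(H,R)$ on $\R^n$ such that
\[
|R-I|\le\tfrac12-\tfrac1L,\qquad[R]_\beta\le L,\qquad\|H\|_{(1)}\le L .
\]

\begin{definition}
We say that $P(\kappa)$ \emph{holds} if for every $L\ge4$ there is $C=C(L)\ge1$ with the
following property. For all $(H,R)\in\cP_L$ and $\Lambda\ge1$ there are $v\in C^{2,\beta}$
and $w\in C^1$ whose defect $\cD=\cD(H,R;v,w)$ satisfies
\begin{equation}
\label{E:P1}
\|\cD\|_\infty\le C\Lambda^{-1},\qquad[\cD]_\beta\le C,
\end{equation}
and such that
\begin{equation}
\label{E:P2}
\|dv\|_\infty\le C,\qquad\|\nabla^2v\|_{(\Lambda^{\kappa+1/2})}\le C\Lambda^\kappa .
\end{equation}
We also require $\|v\|_\infty+\|w\|_{C^1}$ to be bounded in terms of $L$ and $\Lambda$.
\end{definition}

\begin{remark}
\label{R:P}
The last requirement will be evident from the formulas, and we will not return to it. It
suffices to consider $\Lambda\ge\Lambda_0(L)$, since for bounded $\Lambda$ we can take $v=0$
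and $w=0$. Note also that a tensor $E$ satisfies the estimates \eqref{E:P1} as soon as
\begin{equation}
\label{E:front}
\|E\|_{(\lambda)}\lesssim\lambda^{-\beta}\qquad\text{for some }\lambda\ge\Lambda^{1/\beta}.
\end{equation}
\end{remark}

\subsection{A first exponent}
\begin{lemma}
\label{L:start}
$P(\kappa_0)$ holds for $\kappa_0=\beta^{-1}(1-\beta)^{-m}$.
\end{lemma}

\begin{proof}
Let $\lambda_0=\Lambda^{1/\beta}$ and $\lambda_j=\lambda_{j-1}^{1/(1-\beta)}$, so that
$\lambda_m=\Lambda^{\kappa_0}$. Let $\tilde R$ be the mollification of $R$ at the scale
$1/\lambda_0$. Then $R-\tilde R$ satisfies \eqref{E:P1}, and the functions
$a_j=a_j(\tilde R)$ satisfy $\|a_j\|_{C^k}\le C_k\lambda_0^k$.

Apply \eqref{E:plane} to $\tilde R$. The defect with respect to $R$ is
$R-\tilde R+\sum_jE_j$. By \eqref{E:norm},
\[
\|v_j\|_{(\lambda_j)}\lesssim\lambda_j^{-1},\qquad
\|dv_j\|_\infty\lesssim1,\qquad
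\|\nabla^2v_j\|_{(\lambda_j)}\lesssim\lambda_j .
\]
This gives \eqref{E:P2}. Together with \eqref{E:Ej} it also gives
$\|E_j\|_{(\lambda_j)}\lesssim\lambda_{j-1}/\lambda_j=\lambda_j^{-\beta}$, which is
\eqref{E:front}.
\end{proof}

The number $\kappa_0$ is larger than $\kappa_*$ and depends on the dimension. The next
lemma does not involve the dimension at all.

\subsection{Improving the exponent}
\begin{lemma}
\label{L:improve}
Suppose that $P(\kappa)$ holds for $\kappa=\kappa_*+\tau$, $\tau>0$. Then $P(\kappa')$ holds
for
\[
\kappa'=\kappa\cdot\frac{\kappa_*+\tau/(1-\beta)}{\kappa_*+2\tau},
\]
and $\kappa_*<\kappa'<\kappa$.
\end{lemma}

\begin{proof}
Let $(H,R)\in\cP_L$ and let $\Lambda$ be large. Implied constants may depend on $L$, but not
on $\Lambda$. Put
\[
s=\frac{\kappa}{\kappa+\tau}\in(0,1),\qquad K=\Lambda^{\kappa s}.
\]
The number $s$ is chosen so that
\begin{equation}
\label{E:s}
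\kappa s=\kappa_*s+\kappa(1-s)>\kappa_* .
\end{equation}

\smallskip\noindent\emph{Step 1: the first function.}
Let $\delta=4C(2L)\Lambda^{-s}$. For large $\Lambda$ we have $(H,R-\delta I)\in\cP_{2L}$.
Apply $P(\kappa)$ to this pair, with $\Lambda^s$ in place of $\Lambda$. We obtain $(A,w_A)$
such that $R_1=\cD(H,R;A,w_A)$ satisfies
\[
|R_1-\delta I|\le\delta/4,\qquad[R_1]_\beta\lesssim1 .
\]
Moreover $\|dA\|_\infty\lesssim1$. Since $\Lambda^{s(\kappa+1/2)}\le K\Lambda^{1/2}$, we also
have
\begin{equation}
\label{E:A}
\|H\|_{(K\Lambda^{1/2})}+\|\nabla^2A\|_{(K\Lambda^{1/2})}\lesssim K .
\end{equation}

\smallskip\noindent\emph{Step 2: the second function, on a flat background.}
Let $\ell=\delta^{1/\beta}$ and $\hat R(x)=\delta^{-1}R_1(\ell x)$. Then $|\hat R-I|\le1/4$
and $[\hat R]_\beta\lesssim1$. Hence $(0,\hat R)\in\cP_{L'}$, where $L'$ depends only on $L$.
Apply $P(\kappa)$ to this pair, with $\Lambda^{1-s}$ in place of $\Lambda$. Call the result
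$(\hat B,\hat w)$, and let
\[
B(x)=\delta^{1/2}\ell\,\hat B(x/\ell),\qquad w_B(x)=\delta\ell\,\hat w(x/\ell).
\]
The defect $\cD_B=R_1-(dB)^2-2\ns w_B$ satisfies
\begin{equation}
\label{E:DB}
\|\cD_B\|_\infty\lesssim\delta\Lambda^{s-1}\lesssim\Lambda^{-1},\qquad
[\cD_B]_\beta\lesssim\delta\ell^{-\beta}=1 .
\end{equation}
Since $1/\beta=\kappa_*+1/2$, it follows from \eqref{E:s} that
\[
\delta^{1/2}\ell^{-1}\Lambda^{\kappa(1-s)}\lesssim K,\qquad
\ell^{-1}\Lambda^{(\kappa+1/2)(1-s)}\le K\Lambda^{1/2}.
\]
Therefore \eqref{E:P2} yields
\begin{equation}
\label{E:B}
\|dB\|_\infty\lesssim\Lambda^{-s/2},\qquad\|\nabla^2B\|_{(K\Lambda^{1/2})}\lesssim K .
\end{equation}

\smallskip\noindent\emph{Step 3: using $B$ as a phase.}
Define $\lambda$ and $b$ by
\[
\lambda^{1-\beta}=K\Lambda^{-s/2},\qquad b=\Lambda^{-s/2}\lambda^{-1},
\qquad\text{so that}\qquad bK=\lambda^{-\beta}.
\]
We claim that
\begin{equation}
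\label{E:lambda}
\lambda\ge K\Lambda^{1/2}\ge\Lambda^{1/\beta}.
\end{equation}
The second inequality follows from \eqref{E:s}. The first one is equivalent to
$K^\beta\ge\Lambda^{(s+1-\beta)/2}$, and this holds because
$K^\beta\ge\Lambda^{\beta\kappa_*}=\Lambda^{1-\beta/2}$.

Let $\theta=B/b$ and $\zeta=\sqrt2\,b\sin\theta$. As $b$ is constant, Lemma~\ref{L:wave}
gives a $1$-form $z$ with
\[
(d\zeta)^2+2\ns z=(dB)^2-\tfrac12b\sin2\theta\,\nabla^2B .
\]
Put $v=A+\zeta$ and $w=w_A+w_B+z-\zeta\,dA$. By Lemma~\ref{L:comp},
\[
\cD(H,R;v,w)=\cD_B+E,\qquad
E=2\zeta\,(H+\nabla^2A)+\tfrac12b\sin2\theta\,\nabla^2B .
\]
We have $|d\theta|\lesssim\lambda$, so the sines and cosines of $\theta$ and $2\theta$ are
bounded in the norm $\|\cdot\|_{(\lambda)}$. Hence \eqref{E:A}, \eqref{E:B} and
\eqref{E:lambda} imply
\[
\|E\|_{(\lambda)}\lesssim bK=\lambda^{-\beta}.
\]
In view of \eqref{E:front} and \eqref{E:DB}, this proves \eqref{E:P1}.

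Next, $|dv|\le|dA|+\sqrt2\,|dB|\lesssim1$, and
\[
\nabla^2\zeta=-\sqrt2\,b^{-1}\sin\theta\,(dB)^2+\sqrt2\cos\theta\,\nabla^2B .
\]
By \eqref{E:norm} and \eqref{E:lambda},
$\|dB\|_{(\lambda)}\lesssim\Lambda^{-s/2}+K/\lambda\lesssim\Lambda^{-s/2}$. Consequently
\[
\|\nabla^2v\|_{(\lambda)}\lesssim b^{-1}\Lambda^{-s}+K\lesssim\lambda\Lambda^{-s/2}.
\]
The right hand side equals $\Lambda^{\kappa'}$, because
\[
\frac{\kappa s-s/2}{1-\beta}-\frac s2=s\,\frac{\kappa-\beta\kappa_*}{1-\beta}
=s\Big(\kappa_*+\frac{\tau}{1-\beta}\Big)=\kappa' .
\]
Since $\lambda=\Lambda^{\kappa'+s/2}\le\Lambda^{\kappa'+1/2}$, we obtain \eqref{E:P2} with
$\kappa'$ in place of $\kappa$.

Finally, $\kappa'>\kappa s>\kappa_*$, and $\kappa'<\kappa$ because $1/(1-\beta)<2$.
\end{proof}

\begin{remark}
The assumption $\beta<1/2$ was used only in the last line. It is the source of the exponent
$1/4$ in Theorem~\ref{T:main}.
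\end{remark}

\begin{proof}[Proof of Theorem~\ref{T:all}]
Given $\kappa>3/2$, choose $\beta<1/2$ with $\kappa_*<\kappa$. Starting from
Lemma~\ref{L:start} and applying Lemma~\ref{L:improve} repeatedly, we get a decreasing
sequence of exponents for which $P$ holds. Its limit is a fixed point of the continuous map
that appears in Lemma~\ref{L:improve}, so it equals $\kappa_*$. Thus $P(\kappa_1)$ holds for
some $\kappa_1<\kappa$.

Pairs satisfying \eqref{E:data} with $N=1$ belong to $\cP_4$. Apply $P(\kappa_1)$ with
$C(4)\Lambda$ in place of $\Lambda$. The defect is at most $\Lambda^{-1}$, and
$\|\nabla^2v\|_\infty\lesssim\Lambda^{\kappa_1}$. For large $\Lambda$ this is less than
$\Lambda^\kappa$.
\end{proof}

\section{Dimension three}
\label{S4}

\begin{theorem}
\label{T:three}
Every $\kappa>1$ is attainable in dimensions two and three.
\end{theorem}

The case $n=2$ follows from the case $n=3$: replace $(H,R)$ by $(H,R+dx_3^2)$ and restrict
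the solution to the plane $x_3=0$. From now on $n=3$.

\subsection{Charts and states}
Fix an integer $J\ge2$. Let $\nu$ be a large parameter, and let $\mu=\nu^J$. All objects in
this section depend on $\nu$ and on the initial data, and all estimates are uniform in both.

A \emph{chart} is a diffeomorphism $y=(y_1,y_2,y_3)$ of $\R^3$ onto itself. Given a chart,
we write $\partial_i=\partial/\partial y_i$, and we let $\cB_k$ be the class of functions
satisfying
\[
|\partial^\gamma f|\le C_\gamma\,\nu^{k|\gamma|}\qquad\text{for all multi-indices }\gamma .
\]
The same symbol is used for $1$-forms and tensors whose coefficients with respect to
$dy_1,dy_2,dy_3$ are in $\cB_k$. We define a class of tensors
\[
\cU_k=\cB_k+\mu^2\cB_k\,dy_3^2,
\]
and we abbreviate $\cB=\cB_0$, $\cU=\cU_0$. A product of classes denotes finite sums of
products of their elements. The \emph{size} of a chart is measured in the Euclidean norm:
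\[
S(y)=\max\big\{\mu^{-1}\|dy_1\|_\infty,\ \|dy_2\|_\infty,\ \mu\|dy_3\|_\infty\big\}.
\]

\begin{definition}
A \emph{state} $(y,t,H,R)$ consists of a chart, a positive constant and two tensors such
that
\begin{gather}
\label{E:S1}
tH\in\cU,\qquad\nabla^2y_1\in\cU,\qquad\nabla^2y_2\in\mu^{-2}\cU,\qquad\nabla^2y_3=0,\\
\label{E:S2}
t^2R\in dy_1^2+dy_2^2+\mu^2dy_3^2+\nu^{-1}\cU .
\end{gather}
\end{definition}

For $\sigma=\sum\sigma_i\,dy_i$ we have
\begin{equation}
\label{E:cov}
\ns\sigma=\sum_i d\sigma_i\,dy_i+\sigma_1\nabla^2y_1+\sigma_2\nabla^2y_2 .
\end{equation}
In particular, $\sigma\in\cB_k$ implies $\ns\sigma\in\nu^k\cU_k$.

\begin{remark}
\label{R:finite}
We will perform a fixed finite number of explicit operations, and each of them loses
finitely many derivatives. The final estimates therefore depend only on the $C^N$ norm of
the initial data, for some $N$. The functions $v$, the coefficients of the forms $w$, and
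their derivatives are bounded by powers of $\nu$. So are the first and second Euclidean
derivatives of the charts. Hence the bound $C_\Lambda$ in Definition~\ref{D:att} will be
automatic.
\end{remark}

One step of the construction consists of the next two lemmata. In both of them we keep in
reserve the tensor
\[
Z=\nu^2\big(\mu^{-4}dy_1^2+dy_3^2\big).
\]

\subsection{Removing the first direction}
\begin{lemma}
\label{L:remove}
Let $(y,t,H,R)$ be a state. There are $v$ and $w$ such that, after we replace $(y,t,H,R)$
by
\[
\big(\nu^3y,\ \nu^3t,\ H+\nabla^2v,\ \cD(H,R;v,w)\big),
\]
condition \eqref{E:S1} still holds, and
\begin{equation}
\label{E:half}
t^2R\in Z+A\,dy_2^2+2F\,dy_2\,dy_3+\mu^2B\,dy_3^2+\mu^{-4}\cU,
\end{equation}
where $A-\frac12$, $B-1$ and $F$ belong to $\nu^{-1}\cB$.
\end{lemma}

\begin{proof}
By scaling we may assume that $t=1$. We work in the old chart until the last paragraph.
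The tensor $\bar R=R-Z$ also satisfies \eqref{E:S2}, because $J\ge2$. Let
\[
l_1=y_1+y_2+y_3,\qquad l_2=y_1-y_2+y_3,\qquad l_3=y_1-y_3 .
\]
The forms $dl_j$ are a basis, and $dy_1=\frac14dl_1+\frac14dl_2+\frac12dl_3$. Denote the first
row of a tensor by $\pi(T)=T(\partial_1,\cdot)$, so that $\pi((dl_j)^2)=dl_j$.

We first choose the amplitudes. Start with $a^{(0)}=(\frac12,\frac12,\frac1{\sqrt2})$, and
define positive functions $a_j^{(k+1)}$ by
\[
\sum_j\big(a_j^{(k+1)}\big)^2dl_j=\pi\Big(\bar R-\sum_j\nu^{-2j}\big(da_j^{(k)}\big)^2\Big).
\]
This is possible for large $\nu$, since the right hand side is in $dy_1+\nu^{-1}\cB$. By
induction, $a^{(k)}-a^{(0)}\in\nu^{-1}\cB$ and $a^{(k+1)}-a^{(k)}\in\nu^{-2k}\cB$. Take
$a=a^{(2J)}$. Then the tensor
\[
T_0=\bar R-\sum_j\big(a_j^2(dl_j)^2+\nu^{-2j}(da_j)^2\big)
\]
satisfies
\begin{equation}
\label{E:T0}
\pi(T_0)\in\mu^{-4}\cB,\qquad T_0\in\tfrac12dy_2^2+(\mu^2-1)dy_3^2+\nu^{-1}\cU .
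\end{equation}

Let $v=v_1+v_2+v_3$, where $v_j=\sqrt2\,\nu^{-j}a_j\sin(\nu^jl_j)$. Then
$\nabla^2v_j\in\nu^j\cU_j$. By Lemmata~\ref{L:comp} and~\ref{L:wave}, for a suitable $w$ the
defect equals $Z+T_0$ plus a finite sum of terms
\begin{equation}
\label{E:osc}
f(\nu^jl_j)\,T,\qquad T\in\nu^{-1}\cU_{j-1},\qquad j=1,2,3,
\end{equation}
where $f$ is a trigonometric polynomial with mean zero.

Every such $T$ can be written as $T=dl_j\,\sigma+T'$ with $\pi(T')=0$. The form $\sigma$ is
determined linearly by $\pi(T)$, so $\sigma\in\nu^{-1}\cB_{j-1}$ and
$T'\in\nu^{-1}\cU_{j-1}$. If $f_1$ is the primitive of $f$ with mean zero, then
\eqref{E:prod} gives
\[
f(\nu^jl_j)\,dl_j\,\sigma\equiv-f_1(\nu^jl_j)\,\nu^{-j}\ns\sigma,
\qquad\nu^{-j}\ns\sigma\in\nu^{-2}\cU_{j-1}.
\]
This is again a term of the form \eqref{E:osc}, smaller by the factor $\nu^{-1}$. We repeat
the procedure $4J$ times, changing $w$ each time. The terms \eqref{E:osc} are then replaced
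by a tensor in $\nu^{-1}\cU_3$ with vanishing first row, plus a tensor in $\mu^{-4}\cU_3$.

Now pass to the chart $\nu^3y$ and to $t=\nu^3$. The classes $\cB_3$ and $\cU_3$ become $\cB$
and $\cU$. The coefficients of $t^2R$ do not change, so \eqref{E:T0} gives \eqref{E:half}.
The coefficients of $tH$ and of $\nabla^2y_i$ are multiplied by $\nu^{-3}$. Since
$H+\nabla^2v\in\nu^3\cU_3$ in the old chart, \eqref{E:S1} follows.
\end{proof}

\subsection{Bending the second coordinate}
The next lemma uses only a tangential displacement. It turns the two-dimensional part of
\eqref{E:half} into a multiple of $(dp)^2$, where $p$ is a new coordinate.

\begin{lemma}
\label{L:bend}
Suppose that $(y,t,H,R)$ satisfies \eqref{E:S1} and \eqref{E:half}. Then there are a
$1$-form $w$ and a chart $y'$ such that $(y',\mu^4t,H,R-2\ns w)$ is a state, and
$S(y')\lesssim\nu\mu^3S(y)$.
\end{lemma}

\begin{proof}
Again we assume that $t=1$. Define
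\begin{align*}
\theta_1&=\mu^3y_3+\mu y_2,&b_1&=\mu^{-2}\sqrt{(B+F)/2},\\
\theta_2&=3(\mu^3y_3-\mu y_2),&b_2&=\tfrac13\mu^{-2}\sqrt{(B-F)/2}.
\end{align*}
Then $b_j\in\mu^{-2}\cB$, and
\begin{equation}
\label{E:tilt}
b_1^2(d\theta_1)^2+b_2^2(d\theta_2)^2=\mu^2B\,dy_3^2+2F\,dy_2\,dy_3+\mu^{-2}B\,dy_2^2 .
\end{equation}
Put
\[
\psi_j=\sqrt2\,b_j\sin\theta_j,\qquad\psi=\psi_1+\psi_2,\qquad
\phi=A^{-1/2}\psi,\qquad p=y_2+\phi .
\]

\smallskip\noindent\emph{Step 1: admissible errors.}
Let $\cG$ be the class of functions with
$|\partial_1^i\partial_2^j\partial_3^kf|\le C_{ijk}\,\mu^{j+3k}$ for all $i,j,k$. We have
$\phi\in\mu^{-2}\cG$, and in particular $|\partial_2\phi|\lesssim\mu^{-1}$. Hence
$(y_1,p,y_3)$ is a chart, and
\begin{equation}
\label{E:dy2}
dy_2=\frac{dp-\partial_1\phi\,dy_1-\partial_3\phi\,dy_3}{1+\partial_2\phi}
\in\cG\,dp+\mu^{-2}\cG\,dy_1+\mu\,\cG\,dy_3 .
\end{equation}
Let $\cA$ be the class of linear combinations, with coefficients in $\cG$, of the six
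tensors
\begin{equation}
\label{E:adm}
\mu^{-4}dy_1^2,\quad\mu^{-2}dy_1\,dp,\quad\mu^{-2}(dp)^2,\quad
\mu^{-3}dy_1\,dy_3,\quad\mu^{-1}dp\,dy_3,\quad dy_3^2 .
\end{equation}
Substituting \eqref{E:dy2}, we see that $\cA$ also contains the $\cG$-multiples of
\begin{equation}
\label{E:list}
\mu^{-4}\cU,\qquad\mu^{-2}dp\,dy_i\ \ (i=1,2,3),\qquad\mu^{-2}dy_2^2,\qquad
\mu^{-1}dy_2\,dy_3 .
\end{equation}
Write $T_1\sim T_2$ if $T_1-T_2\equiv T$ for some $T\in\cA$. Our aim is to show that
\begin{equation}
\label{E:goal}
R\sim Z+A\,(dp)^2 .
\end{equation}

\smallskip\noindent\emph{Step 2: $A(dp)^2\sim A\,dy_2^2+(d\psi)^2$.}
If $f\in\cB$, then $\nabla^2f\in\cU$, and hence
\begin{equation}
\label{E:sq}
d(\phi^2)\,df\equiv-\phi^2\nabla^2f\sim0,\qquad d(\psi^2)\,df\equiv-\psi^2\nabla^2f\sim0 .
\end{equation}
Expand $A(dp)^2=A\,dy_2^2+2A\,dy_2\,d\phi+A(d\phi)^2$. For the middle term we use
\eqref{E:prod} and $dy_2=dp-d\phi$:
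\[
A\,dy_2\,d\phi\equiv-\phi\,dA\,dp+\tfrac12d(\phi^2)\,dA-A\phi\,\nabla^2y_2\sim0 .
\]
Here the first term is in \eqref{E:list}, the second one is covered by \eqref{E:sq}, and the
third one is in $\mu^{-4}\cG\,\cU$ by \eqref{E:S1}. Next, with $f=\frac12\log A$,
\[
A(d\phi)^2=(d\psi-\psi\,df)^2=(d\psi)^2-d(\psi^2)\,df+\psi^2(df)^2\sim(d\psi)^2 .
\]

\smallskip\noindent\emph{Step 3: $(d\psi)^2\sim b_1^2(d\theta_1)^2+b_2^2(d\theta_2)^2$.}
Since $\nabla^2\theta_j\in\mu^{-1}\cU$, all error terms in Lemma~\ref{L:wave} belong to
$\mu^{-4}\cG\,\cU$. Thus $(d\psi_j)^2\sim b_j^2(d\theta_j)^2$, and it remains to show that
$d\psi_1\,d\psi_2\sim0$. For this purpose we allow complex coefficients, and take real parts
at the end. Consider the classes of $1$-forms
\[
\Omega'=\cB\,dy_1+\mu\,\cB\,dy_2+\cB\,dy_3,\qquad\Omega=\Omega'+\mu^3\cB\,dy_3 .
\]
Let $\Theta=k\mu^3y_3+l\mu y_2$, where $k\neq0$ and $l$ are fixed integers. By
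\eqref{E:prod},
\[
ik\,e^{i\Theta}\mu^3dy_3\,\sigma\equiv-e^{i\Theta}\big(il\mu\,dy_2\,\sigma+\ns\sigma\big).
\]
By \eqref{E:cov}, the expression in parentheses lies in $\Omega'\Omega+\cU$ if
$\sigma\in\Omega$, and in $\Omega'\Omega'+\cU$ if $\sigma\in\Omega'$. Applying this twice, we
find:
\begin{equation}
\label{E:ibp}
\text{if }T\in\Omega\Omega,\text{ then }e^{i\Theta}T\equiv e^{i\Theta}T'
\text{ for some }T'\in\Omega'\Omega'+\cU .
\end{equation}
Moreover, \eqref{E:list} shows that
\begin{equation}
\label{E:rest}
\mu^{-4}e^{i\Theta}(\Omega'\Omega'+\cU)\subset\cA+\mu^{-3}e^{i\Theta}\cB\,dy_1\,dy_2,
\qquad
\mu^{-5}e^{i\Theta}(\Omega'\Omega'+\cU)\subset\cA .
\end{equation}

Both $d\psi_j$ and $d\phi$ are sums of forms in $\mu^{-2}e^{\pm i\theta_j}\Omega$. Hence
$d\psi_1\,d\psi_2$ is a sum of tensors in $\mu^{-4}e^{i\Theta}\Omega\Omega$ with
$\Theta=\pm\theta_1\pm\theta_2$, and for these phases $k\in\{\pm2,\pm4\}$. By \eqref{E:ibp}
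and \eqref{E:rest}, we are left with terms
\[
\mu^{-3}fe^{i\Theta}dy_1\,dy_2=\mu^{-3}fe^{i\Theta}dy_1\,dp-\mu^{-3}fe^{i\Theta}dy_1\,d\phi,
\qquad f\in\cB .
\]
The first term on the right belongs to $\cA$. The second one is a sum of tensors in
$\mu^{-5}e^{i(\Theta\pm\theta_j)}\Omega\Omega$. For these phases $k$ is odd, and so it is not
zero. One more application of \eqref{E:ibp} and \eqref{E:rest} gives
$d\psi_1\,d\psi_2\sim0$.

Now \eqref{E:goal} follows from Steps~2 and~3, \eqref{E:half} and \eqref{E:tilt}. We choose
$w$ so that $R-2\ns w\in Z+A(dp)^2+\cA$.

\smallskip\noindent\emph{Step 4: the new chart.}
Let
\[
y'=\big(\mu^4p/\sqrt2,\ \ \nu\mu^2y_1,\ \ \nu\mu^3y_3\big).
\]
Note that the first two coordinates have exchanged roles. Denote the classes associated
with $y'$ by $\cB'$ and $\cU'$. The coordinate vector fields of the chart $(y_1,p,y_3)$ are
\[
\partial_1-\frac{\partial_1\phi}{1+\partial_2\phi}\,\partial_2,\qquad
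\frac{1}{1+\partial_2\phi}\,\partial_2,\qquad
\partial_3-\frac{\partial_3\phi}{1+\partial_2\phi}\,\partial_2 .
\]
They map $\cG$ into $\cG$, $\mu\cG$ and $\mu^3\cG$, respectively. Therefore
$\cG\subset\cB'$. Expressing the six tensors \eqref{E:adm} in terms of $dy'$, we get
\begin{equation}
\label{E:incl}
\mu^8\cA\subset\nu^{-1}\cU' .
\end{equation}
Since
\[
\mu^8\big(A(dp)^2+Z\big)=2A\,(dy_1')^2+(dy_2')^2+\mu^2(dy_3')^2,
\]
condition \eqref{E:S2} holds with $t=\mu^4$.

We turn to \eqref{E:S1}. By \eqref{E:list}, the tensors $\mu^{-4}H$, $\mu^{-4}\nabla^2y_1$
and $\mu^{-4}\nabla^2y_2$ belong to $\cA$. By \eqref{E:cov}, \eqref{E:adm} and
\eqref{E:list},
\[
\mu^{-4}\nabla^2\phi\in\mu^{-6}\cG\,(\Omega\Omega+\cU)\subset\cA .
\]
Hence $\mu^4H$ and $\nabla^2y_1'$ belong to $\mu^8\cA\subset\cU'$, while
$\nabla^2y_2'\in\nu\mu^6\cA\subset\mu^{-2}\cU'$ by \eqref{E:incl}. Clearly $\nabla^2y_3'=0$.

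Finally, $|dp|\lesssim\mu^{-2}|dy_1|+|dy_2|+\mu|dy_3|\lesssim S(y)$, and so
$S(y')\lesssim\nu\mu^3S(y)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:three}}
Let $(H,R)$ satisfy \eqref{E:data}. We first produce a state. Apply \eqref{E:plane} to
$R-\mu^{-1}I$ with the frequencies $\lambda_j=\mu^{3j}$, and put $\lambda=\lambda_m$. Let
$H_0=H+\nabla^2v$, and let $R_0=\mu^{-1}I+\sum_jE_j$ be the defect with respect to $R$. By
\eqref{E:Ej}, the Cartesian coefficients of $\lambda^{-1}H_0$ and of
$\mu^3(R_0-\mu^{-1}I)$ have derivatives of order $k$ bounded by $C_k\lambda^k$. Let
\[
y=\mu\lambda\,(\mu x_1,\mu x_2,x_3),\qquad t=\mu^{5/2}\lambda .
\]
Then $t^2\mu^{-1}I=dy_1^2+dy_2^2+\mu^2dy_3^2$, and the two tensors above belong to
$\mu^{-3}\lambda^{-2}\cU$. Hence $tH_0\in\mu^{-1/2}\cU$ and
$t^2(R_0-\mu^{-1}I)\in\mu^{-1}\cU$. Thus $(y,t,H_0,R_0)$ is a state. Both $t$ and $S(y)$ are
powers of $\mu$ with absolute exponents.

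Now apply Lemma~\ref{L:remove} followed by Lemma~\ref{L:bend}, and do this $Q$ times. Each
step multiplies $t$ by $\nu^3\mu^4$, and $S(y)$ by at most $C\nu^4\mu^3$. By
Lemma~\ref{L:comp}, there is a single pair $(v,w)$ such that the tensors of the last state
are $H+\nabla^2v$ and $\cD(H,R;v,w)$. A tensor in $\cU$ has Euclidean norm at most
$C\mu^2S(y)^2$. Therefore, with an absolute constant $c$,
\begin{align*}
\|\cD(H,R;v,w)\|_\infty&\lesssim\mu^c(\nu^2\mu^{-2})^Q=\nu^{cJ-(2J-2)Q},\\
\|\nabla^2v\|_\infty&\lesssim\mu^c(\nu^5\mu^2)^Q=\nu^{cJ+(2J+5)Q}.
\end{align*}
Given $\kappa>1$, we can choose first $J$ and then $Q$ so large that there is a number
$\gamma>0$ with
\[
\gamma<(2J-2)Q-cJ,\qquad\kappa\gamma>(2J+5)Q+cJ .
\]
For large $\Lambda$ take $\nu=\Lambda^{1/\gamma}$. In view of Remark~\ref{R:finite}, all
requirements of Definition~\ref{D:att} are met.\hfill$\Box$

\section{Isometric immersions}
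\label{S5}

\subsection{Increasing the metric in one chart}
\begin{proposition}
\label{P:local}
Let $0<\alpha<1/2$, and suppose that some $\kappa<(1-\alpha)/(2\alpha)$ is attainable in
dimension $n$. For every $\Gamma\ge1$ there are constants $a_*,C>0$ with the following
property. Let $B\subset\R^n$ be a ball, and assume that
\begin{itemize}
\item $u_0\in C^{1,\alpha}(\overline B;\R^{n+1})$, $u_0^*e\in C^{0,2\alpha}(\overline B)$
and $\Gamma^{-1}I\le u_0^*e\le\Gamma I$;
\item $h\in C^{0,2\alpha}(\overline B)$ is a tensor with $|h-I|\le1/8$;
\item $\rho\in C_c^\infty(B)$ and $0\le\rho\le a_0$, where $0<a_0\le a_*$.
\end{itemize}
Then for every $\eps>0$ there is $u\in C^{1,\alpha}(\overline B;\R^{n+1})$, equal to $u_0$
outside $\supp\rho$, such that
\[
u^*e=u_0^*e+\rho^2h,\qquad\|u-u_0\|_\infty\le\eps,\qquad\|Du-Du_0\|_\infty\le Ca_0 .
\]
\end{proposition}

\begin{remark}
It is important that $a_*$ and $C$ do not depend on the H\"older norms of the data. Those
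norms affect only the length scale at which the construction starts.
\end{remark}

\begin{proof}
Let $g=u_0^*e+\rho^2h$. Extend $h$ to $\R^n$ by composing it with the nearest point
projection onto $\overline B$.

\smallskip\noindent\emph{Step 1: parameters.}
Let $N$ be as in Definition~\ref{D:att}. By $C_*$ we denote constants that depend only on
$n$ and $N$. Fix $\theta\in(0,1)$ so small that $C_*\theta\le1/16$ for the finitely many
such constants that occur below. Then fix $\Lambda$ so large that Definition~\ref{D:att}
applies and that $b=(\theta\Lambda/18)^{1/2}$ satisfies
\begin{equation}
\label{E:b}
b\ge4,\qquad8\Lambda^\kappa\le\theta\,b^{1/\alpha-1}.
\end{equation}
This is possible because $\kappa<(1-\alpha)/(2\alpha)$. The constants in $O(\cdot)$ may
depend on $\Gamma$ and on everything fixed so far. They do not depend on $u_0$, $h$, $\rho$,
$a_0$ or on the index $q$. The number $a_*$ is chosen last, and it is small.

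Let $a_q=a_0b^{-q}$ and $\ell_q=\ell_0b^{-q/\alpha}$. We take $\ell_0$ much smaller than the
distance from $\supp\rho$ to $\partial B$, and so small that for all $q\ge0$,
$|x-y|\le\ell_q$ and $1\le j\le N$,
\begin{equation}
\label{E:small}
\begin{gathered}
|Du_0(x)-Du_0(y)|\le a_0a_q,\qquad\ell_q^j\|D^j\rho\|_\infty\le a_0a_q^2,\\
|g(x)-g(y)|+|h(x)-h(y)|\le a_0a_q^2 .
\end{gathered}
\end{equation}
This can be done because $\ell_q^\alpha/a_q=\ell_0^\alpha/a_0$ and $\alpha<1/2$.

Fix a smooth function $\chi_*:\R\to[0,1]$ equal to $0$ on $(-\infty,2]$ and to $1$ on
$[3,\infty)$. Define $\rho_q\ge0$ by
\[
\rho_q^2=(1-\chi_q^2)\rho^2+\chi_q^2a_q^2,\qquad\chi_q=\chi_*(\rho/a_q).
\]
Then $\rho_0=\rho$ and $\min\{\rho,a_q\}\le\rho_q\le3a_q$. We will construct $C^1$ maps $u_q$
such that, with $G_q=g-u_q^*e-\rho_q^2h$,
\begin{enumerate}
\item[(i)] $u_q=u_0$ on $\{\rho<2a_q\}$, and hence $G_q=0$ there;
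\item[(ii)] $|G_q|\le\theta a_q^2$;
\item[(iii)] $|Du_q(x)-Du_q(y)|\le\theta a_q$ whenever $|x-y|\le\ell_q$.
\end{enumerate}
For $q=0$ this follows from \eqref{E:small} if $a_*\le\theta$.

\smallskip\noindent\emph{Step 2: the next map.}
Suppose that $u_q$ is given. We rescale the domain and the target by $1/\ell_q$, which does
not affect first derivatives, and we write $u=u_q$, $a=a_q$, $\chi=\chi_{q+1}$. On
$\supp\chi$ let $\omega=(\rho_q^2-a_{q+1}^2)^{1/2}$. Then
\[
\rho_{q+1}^2=\rho_q^2-\chi^2\omega^2,\qquad a/b\le\omega\le3a,\qquad
\omega\ge a/2\ \text{ where }\rho\ge a .
\]
Both $\chi$ and $\omega/a$ are fixed smooth functions of $\rho/a$. By \eqref{E:small}, their
derivatives of orders $1,\dots,N$ are $O(a)$.

Call a point $x$ \emph{outer} if $\rho(x)\le\frac32a$. By (i) and \eqref{E:small}, $u=u_0$
and $G_q=0$ on the unit ball centered at an outer point. All points where $\chi<1$ are
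outer. Set $t=a_0$ at outer points, and $t=\theta$ elsewhere. Define
\[
\tilde u=u*\eta,\qquad
\tilde G=(g-\rho_q^2h)*\eta-\tilde u^*e=G_q*\eta+\big((u^*e)*\eta-\tilde u^*e\big).
\]
By Lemma~\ref{L:moll}, (ii), (iii) and \eqref{E:small}, near $\supp\chi$ we have
\begin{equation}
\label{E:tilde}
|\tilde u-u|+|D\tilde u-Du|\le2ta,\qquad
|D^{j+2}\tilde u|\le C_*ta,\qquad|D^j\tilde G|\le C_*ta^2
\end{equation}
for $0\le j\le N$, and
\begin{equation}
\label{E:met}
\tilde u^*e+\tilde G=g-\rho_q^2h+O(a_0a^2).
\end{equation}
In particular $\tilde u^*e=u_0^*e+O(a_0^2)$, so $\tilde u$ is an immersion there. Let
$\mathbf n$ be its oriented unit normal and $\II=D^2\tilde u\cdot\mathbf n$. Let $T_i$ be the
tangent fields with $T_i\cdot\partial_j\tilde u=\delta_{ij}$. The derivatives of $\mathbf n$
and $T_i$ of orders $1,\dots,N$ are $O(a)$. Define smooth tensors on $\R^n$ by
\[
H=\frac{\chi}{\omega}\,\II,\qquad R=h*\eta+\frac{\chi}{\omega^2}\,\tilde G .
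\]
We have $\omega\ge a/2$ at the points that are not outer, and $t=a_0$ at the other points.
Hence \eqref{E:tilde} and \eqref{E:small} give
\[
\|H\|_{C^N}+\|R-I\|_{C^N}\le\tfrac18+C_*\theta+O(a_0)\le\tfrac14 .
\]
Let $v$ and $w$ be given by Definition~\ref{D:att}, and let $\cD$ be their defect. Put
\[
u_{q+1}=u+\chi(\tilde u-u)+P,\qquad
P=\chi\omega v\,\mathbf n+\chi^2\omega^2\sum_iw_iT_i .
\]
Property (i) is clear. Outside $\supp\chi$ we have $G_{q+1}=0$.

\smallskip\noindent\emph{Step 3: the metric.}
We have
\begin{equation}
\label{E:DP}
DP=\chi\omega\,\mathbf n\otimes dv+O(a^2),
\end{equation}
and
\[
\partial_i\tilde u\cdot\partial_jP
=\partial_j(\chi^2\omega^2w_i)-\partial_i\partial_j\tilde u\cdot P
=\chi^2\omega^2\partial_jw_i-\chi\omega v\,\II_{ij}+O(a^3).
\]
Since $(dv)^2+2\ns w=R+2vH-\cD$, it follows that
\[
(\tilde u+P)^*e=\tilde u^*e+\chi^2\omega^2(h*\eta-\cD)+\chi^3\tilde G
+2(\chi^3-\chi)\omega v\,\II+O(a^3).
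\]
Where $\chi<1$, we have $\tilde G=O(a_0a^2)$ and $\II=O(a_0a)$. Using \eqref{E:met} and
\eqref{E:small} we conclude that
\begin{equation}
\label{E:new}
(\tilde u+P)^*e=g-\rho_{q+1}^2h-\chi^2\omega^2\cD+O(a_0a^2).
\end{equation}
On $\supp\chi$ we have $u_{q+1}=\tilde u+P+z$, where $z=(1-\chi)(u-\tilde u)$ is supported at
outer points. There
\[
Dz=(1-\chi)(Du-D\tilde u)+O(a_0a^2)=O(a_0a).
\]
Moreover, at outer points $G_q=0$, so by \eqref{E:tilde} and \eqref{E:met},
\[
D\tilde u^{\mathsf T}(Du-D\tilde u)+(Du-D\tilde u)^{\mathsf T}D\tilde u
=u^*e-\tilde u^*e-(u-\tilde u)^*e=O(a_0a^2).
\]
As $DP=O(a)$, adding $z$ changes the metric by $O(a_0a^2)$. Thus \eqref{E:new} yields
\[
|G_{q+1}|\le9a^2\Lambda^{-1}+O(a_0a^2)=\tfrac12\theta a_{q+1}^2+O(a_0a^2).
\]
This proves (ii), provided that $a_*$ is small.

\smallskip\noindent\emph{Step 4: the oscillation.}
Let $|x-y|\le r=b^{-1/\alpha}$; this is $\ell_{q+1}$ in the rescaled coordinates. By
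\eqref{E:DP},
\[
|DP(x)-DP(y)|\le3a\Lambda^\kappa r+O(a^2).
\]
Consider next $\bar u=u+\chi(\tilde u-u)$. If $\rho(x)\ge a$, then $\chi=1$ on $B(x,1)$, and
\eqref{E:tilde} gives $|D\bar u(x)-D\bar u(y)|\le ar$. If $\rho(x)<a$, then all points of
$B(x,1)$ are outer, and \eqref{E:small} and \eqref{E:tilde} give
$|D\bar u(x)-D\bar u(y)|=O(a_0a)$. In both cases, by \eqref{E:b},
\[
|Du_{q+1}(x)-Du_{q+1}(y)|\le4a\Lambda^\kappa r+O(a_0a)\le\tfrac12\theta a_{q+1}+O(a_0a).
\]
This proves (iii) for small $a_*$.

\smallskip\noindent\emph{Step 5: the limit.}
In the original coordinates,
\[
\|u_{q+1}-u_q\|_\infty=O(a_q\ell_q),\qquad\|Du_{q+1}-Du_q\|_\infty=O(a_q).
\]
Hence $u_q$ converges in $C^1$ to a map $u$ with $\|Du-Du_0\|_\infty=O(a_0)$. If $\ell_0$ is
small, then $\|u-u_0\|_\infty\le\eps$. By (ii), $u^*e=g$. By (iii),
\[
|Du(x)-Du(y)|=O(a_q)=O\big(a_0\ell_0^{-\alpha}\ell_q^\alpha\big)
\qquad\text{whenever }|x-y|\le\ell_q .
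\]
Since the ratio $\ell_q/\ell_{q+1}$ is constant, $u\in C^{1,\alpha}$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}
The number $(1-\alpha)/(2\alpha)$ is larger than $3/2$ if $\alpha<1/4$, and larger than $1$
if $\alpha<1/3$. By Theorems~\ref{T:all} and~\ref{T:three}, Proposition~\ref{P:local}
applies.

Multiplying $\underline u$ by a number slightly less than $1$ and smoothing it, we may assume
that $\underline u$ is smooth and that $h=g-\underline u^*e$ is positive definite. If $\cM$
has a boundary, we extend $\underline u$ and $g$ to a slightly larger manifold, keeping these
properties. Cover $\cM$ by finitely many coordinate balls $B_i$ such that $|h-I|\le1/8$ on
$\overline B_i$, in the respective coordinates. Choose nonnegative functions
$\varphi_i\in C_c^\infty(B_i)$ such that $\sum\varphi_i^2\le1$, with equality on $\cM$.

Let $k$ be a large integer. For each $i$, apply Proposition~\ref{P:local} $k$ times in $B_i$,
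with $\rho=\varphi_i/\sqrt k$ and $a_0=1/\sqrt k$. All intermediate metrics are of class
$C^{0,2\alpha}$ and lie between $\underline u^*e$ and $g$. Therefore one value of $\Gamma$
works for all steps, and $k$ can be fixed in advance. After these finitely many steps we have
a map $u\in C^{1,\alpha}$ with $u^*e=g$ on $\cM$. It is as close to $\underline u$ as we wish.

Finally, suppose that $\underline u$ is an embedding, and let $d$ be the distance defined by
$\underline u^*e$. We take $k$ so large that each step adds a map which is
$\frac14$-Lipschitz with respect to $d$. Suppose that before some step we have a $C^1$
embedding $u$ of $\cM$ with $u^*e\ge\underline u^*e$. Then there are $r,c>0$ such that
\[
|u(x)-u(y)|\ge\tfrac12d(x,y)\ \text{ if }d(x,y)\le r,\qquad
|u(x)-u(y)|\ge c\ \text{ if }d(x,y)\ge r .
\]
If we perform this step with $\eps<c/3$, the new map is injective on $\cM$, and hence it is
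an embedding. The proof is complete.\hfill$\Box$

\subsection{Optimality}
The fact that the derivative of an isometric immersion may be only half as regular as the
metric goes back to K\"all\'en \cite{Kallen}. Here is a simple example.

\begin{proposition}
\label{P:sharp}
Let $n\ge2$ and $0<\alpha<1/2$. Consider the metric $g=I+|x_1|^{2\alpha}dx_2^2$ on $\R^n$,
which is of class $C^{0,2\alpha}$. If $\alpha<\alpha'\le1$, then no neighborhood of the
origin admits an isometric immersion of class $C^{1,\alpha'}$ into any Euclidean space.
\end{proposition}

\begin{proof}
Suppose that $u$ is such an immersion. After restricting it to a plane, we may assume that
$n=2$. Take a nonzero function $\varphi\ge0$, smooth and compactly supported in
$\{x_1>0\}$, and let $\Phi$ be the cofactor matrix of $\nabla^2\varphi$. It is divergence
free, so it annihilates constant tensors and symmetric gradients.

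For small $\ell>0$ write $u(\ell x)=u(0)+\ell Ax+\ell z(x)$, where $A=Du(0)$. Then
$|Dz|\lesssim\ell^{\alpha'}$ on $\supp\varphi$, and
\[
g(\ell x)=A^{\mathsf T}A+2\ns(A^{\mathsf T}z)+Dz^{\mathsf T}Dz .
\]
Hence $\int g(\ell x):\Phi\,dx=O(\ell^{2\alpha'})$. On the other hand, this integral equals
\[
\ell^{2\alpha}\int x_1^{2\alpha}\,\partial_1^2\varphi\,dx
=2\alpha(2\alpha-1)\,\ell^{2\alpha}\int x_1^{2\alpha-2}\varphi\,dx,
\]
which is a nonzero multiple of $\ell^{2\alpha}$. Letting $\ell\to0$ gives a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bor1} Yu. F. Borisov, \emph{The parallel translation on a smooth surface. I--IV},
Vestnik Leningrad. Univ. \textbf{13} (1958) and \textbf{14} (1959).

\bibitem{Bor2} Yu. F. Borisov, \emph{$C^{1,\alpha}$-isometric immersions of Riemannian
spaces}, Dokl. Akad. Nauk SSSR \textbf{163} (1965), 11--13.

\bibitem{CHI} W. Cao, J. Hirsch, D. Inauen, \emph{A Nash--Kuiper theorem for isometric
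immersions beyond Borisov's exponent}, arXiv:2503.13867.

\bibitem{CS} W. Cao, L. Sz\'ekelyhidi Jr., \emph{Global Nash--Kuiper theorem for compact
manifolds}, J. Differential Geom. \textbf{122} (2022), 35--68.

\bibitem{CDS} S. Conti, C. De Lellis, L. Sz\'ekelyhidi Jr., \emph{$h$-principle and rigidity
for $C^{1,\alpha}$ isometric embeddings}, in: Nonlinear partial differential equations, Abel
Symp. \textbf{7}, Springer, 2012, 83--116.

\bibitem{DIS} C. De Lellis, D. Inauen, L. Sz\'ekelyhidi Jr., \emph{A Nash--Kuiper theorem for
$C^{1,1/5-\delta}$ immersions of surfaces in 3 dimensions}, Rev. Mat. Iberoam. \textbf{34}
(2018), 1119--1152.

\bibitem{Gromov} M. Gromov, \emph{Geometric, algebraic, and analytic descendants of Nash
isometric embedding theorems}, Bull. Amer. Math. Soc. \textbf{54} (2017), 173--245.

\bibitem{HMS} P. Haj\l{}asz, J. Mirra, A. Schikorra, \emph{H\"older continuous mappings,
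differential forms and the Heisenberg groups}, arXiv:2503.11506.

\bibitem{Hirsch} M. W. Hirsch, \emph{Immersions of manifolds}, Trans. Amer. Math. Soc.
\textbf{93} (1959), 242--276.

\bibitem{Inauen} D. Inauen, \emph{Flexibility of codimension one $C^{1,\theta}$ isometric
immersions}, arXiv:2603.08382.

\bibitem{IL} D. Inauen, M. Lewicka, \emph{Flexibility for the Monge--Amp\`ere system implies
flexibility for isometric immersions into Riemannian manifolds}, arXiv:2611.24712.

\bibitem{Kallen} A. K\"all\'en, \emph{Isometric embedding of a smooth compact manifold with a
metric of low regularity}, Ark. Mat. \textbf{16} (1978), 29--50.

\bibitem{Kuiper} N. H. Kuiper, \emph{On $C^1$-isometric imbeddings. I, II}, Indag. Math.
\textbf{17} (1955), 545--556, 683--689.

\bibitem{Lew} M. Lewicka, \emph{The Monge--Amp\`ere system: convex integration in arbitrary
dimension and codimension}, arXiv:2210.04363.

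\bibitem{LL} M. Lewicka, H. Li, \emph{Flexibility of the isometric immersion system in
arbitrary dimension and codimension and the energy scaling of prestrained thin films},
arXiv:2607.15838.

\bibitem{LP} M. Lewicka, M. R. Pakzad, \emph{Convex integration for the Monge--Amp\`ere
equation in two dimensions}, Anal. PDE \textbf{10} (2017), 695--727.

\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60} (1954),
383--396.

\bibitem{Sch} A. Schikorra, \emph{H\"older maps under Pfaffian constraints},
arXiv:2607.03667.

\end{thebibliography}

\end{document}
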